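# Global smooth solutions of the unsteady Prandtl system for every favorable pressure, and a wall-shear criterion for breakdown

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jia, Lei and Yuan recently constructed global classical monotone solutions of the unsteady Prandtl system for a constant outer flow and an impermeable wall. We prove global existence, uniqueness and smoothness up to the wall for every smooth positive outer flow with favorable pressure, with arbitrary suction or blowing. No rate of convergence to the outer flow is assumed, and the vorticity of the data may be merely measurable. For an arbitrary pressure, we show that a solution can break down only through vanishing wall shear at points of adverse pressure. For steady outer flows, favorable pressure is necessary and sufficient for all solutions to be global.

## 1. Introduction

We study, for $t,x,y>0$,
$$
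\begin{cases}
u_t+uu_x+vu_y-u_{yy}=-p_x,\qquad u_x+v_y=0,\\
u|_{y=0}=0,\quad v|_{y=0}=v_w(t,x),\quad \lim_{y\to\infty}u=U(t,x),\\
u|_{t=0}=u_0,\quad u|_{x=0}=u_1,
\end{cases}\tag{1.1}
$$
in Oleinik's class $u_y>0$. Throughout, $U,v_w\in C^\infty([0,\infty)^2)$, $U>0$, and
$$P:=-p_x=U_t+UU_x .$$
The pressure is *favorable* if $p_x\le0$.

### 1.1. Previous results

Oleinik constructed classical solutions on $(0,T)\times(0,X)$ when $T$ or $X$ is small. Oleinik and Samokhin asked when smallness can be removed [OS, p. 500, Question 4].

For favorable pressure and exponential convergence to the outer flow, Xin and Zhang [XZ] constructed global weak solutions. Xin, Zhang and Zhao [XZZ] proved their uniqueness and their interior regularity in Crocco variables. As explained in [JLY, Remark 1.3], regularity in physical variables requires estimates up to the wall.

The strongest result on classical solutions known to us is that of Jia, Lei and Yuan [JLY, Theorem 1.3]. They obtain global classical solutions, smooth for $t,x>0$, $y\ge0$, under these hypotheses:

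- $U\equiv1$ and $v_w\equiv0$;
- $\partial_yu_i$ is comparable to $(1-u_i)^m$ with $1\le m\le3/2$, or to the Gaussian rate;
- the data satisfy high-order compatibility conditions and weighted derivative bounds as $y\to\infty$.

They expect, but do not prove, extensions to favorable pressure and to $1\le m<2$.

For adverse pressure, Wang and Zhu [WZ] showed that the first zero of $u_y$ for a classical solution lies on the wall, and gave conditions for back-flow.

### 1.2. Formulation

We use the unnormalized Crocco variables $z=u$, $\omega(t,x,z)=u_y$ and $f=1/\omega$, so that $y=\int_0^u f\,dz$. Put
$$
s=U-z,\qquad \mathcal T=\partial_t+z\partial_x,\qquad \mathcal D=\mathcal T+P\partial_z,\qquad J=Pf+\omega_z .
$$
Bernoulli's law says that $\mathcal Ds=-sU_x$. With $v=v_w-\int_0^yu_x$, the chain rule gives
$$
u_t+uu_x+vu_y-u_{yy}-P=-\omega\Big[\partial_t\!\int_0^z\! f\,dz'+\partial_x\!\int_0^z\! z'f\,dz'+J-v_w\Big].\tag{1.2}
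$$
So (1.1) becomes
$$
\mathcal Tf+\partial_zJ=0\quad(\text{that is, }\mathcal D\omega=\omega^2\omega_{zz}),\qquad J|_{z=0}=v_w .\tag{1.3}
$$

The data are described by $\omega_0(x,z)$ and $\omega_1(t,z)$, with $f_i=1/\omega_i$. We call them **admissible** if they are measurable and, for $t,x$ in any bounded set, they are bounded above, and bounded away from zero on $\{s\ge\delta\}$ for each $\delta>0$. All $C^1$ data that increase from $0$ to $U$ with $0<\partial_yu_i\le C$ are admissible. We allow $\int f_i\,dz<\infty$, in which case $u_i=U$ for large $y$.

For finite $T,X$ let
$$
\Omega=\{0<t<T,\ 0<x<X,\ 0\le z<U\},\qquad \Omega^*=\{0\le t<T,\ 0\le x<X,\ 0\le z<U\}.
$$

**Definition.** A *solution on $[0,T]\times[0,X]$* is a bounded function $\omega>0$ on $\Omega$ such that:

1. $\omega$ is bounded away from zero on each set $\{s\ge\delta\}$;
2. $\omega\to0$ as $z\to U$, for a.e. $(t,x)$;
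3. $\omega_z\in L^2_{\rm loc}(\Omega^*)$, and for all $\phi\in C_c^\infty(\Omega^*)$,
$$
\int_\Omega \big(f\,\mathcal T\phi+(J-v_w)\phi_z\big)+\int_{t=0}f_0\phi+\int_{x=0}zf_1\phi=0 .\tag{1.4}
$$

Suppose that $u$ solves (1.1), that $u,u_t,u_x,u_y,u_{yy}$ are continuous up to the boundary, that $0<u_y\le C$, and that $u_y\to0$ as $y\to\infty$. Then $u$ gives a solution in this sense: multiply the bracket in (1.2) by $\phi_z$ and integrate by parts.

The data are **compatible to order $k$** if there is a positive $f^\circ\in C^{2k}(\{t,x\ge0,\ 0\le z<U\})$ with the following properties. It equals $f_0$ at $t=0$ and $f_1$ at $x=0$. With $J^\circ=Pf^\circ+(1/f^\circ)_z$, the residuals
$$
R=\mathcal Tf^\circ+\partial_zJ^\circ,\qquad B=J^\circ|_{z=0}-v_w
$$
are $O(\min(t,x)^k)$ on compact sets. This imposes no condition as $z\to U$.

### 1.3. Results

**Theorem 1.** *Let $p_x\le0$, let $v_w$ be arbitrary, and let the data be admissible. Then (1.1) has a unique solution for all $T$ and $X$, and*
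$$u,v\in C^\infty\big((0,\infty)^2\times[0,\infty)\big).$$
*If moreover $u_0,u_1<U$ and the data are compatible to order $2$, then $u,u_y\in C^1([0,\infty)^3)$, so the solution is classical in the closed domain.*

Theorem 1 follows from a result valid for every pressure.

**Theorem 2.** *Fix $X<\infty$ and admissible data. There is a unique maximal solution on $[0,T^*)\times[0,X]$, with $0<T^*\le\infty$. It has the following properties.*

**(a)** *The functions $u,v$ are smooth and solve (1.1) for $0<t<T^*$, $0<x<X$, $y\ge0$. The data are attained in $L^1_{\rm loc}$. Two solutions on $[0,T]\times[0,X]$ satisfy, with $K=\sup|U_x|$,*
$$
\iint s|f-\tilde f|(t)\,dx\,dz\le e^{Kt}\Big(\iint s|f_0-\tilde f_0|\,dx\,dz+\int_0^t\!\!\int zs|f_1-\tilde f_1|\,dz\,dt'\Big).\tag{1.5}
$$

**(b)** *If $T^*<\infty$, then*
$$
\int_0^{T^*}\Lambda(t)^2\,dt=\infty,\qquad\text{where }\ \Lambda(t)=\sup_{0<x<X}\frac{(p_x)_+(t,x)}{u_y(t,x,0)} .
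$$

**(c)** *Suppose $u_0,u_1<U$. If the data are compatible to order $2$, then $u,u_y\in C^1([0,T^*)\times[0,X)\times[0,\infty))$. If they are compatible to every order, then $u$ is $C^\infty$ on this set.*

**(d)** *Let $T<T^*$, $\bar U=\sup_{[0,T]\times[0,X]}U$ and $I(s)=s\sqrt{\log(e\bar U/s)}$. For $t\le T$,*
$$u_y\le C\,(t^{-1/2}+x^{-1/2})\,I(U-u),$$
*where $C$ is independent of the data. If $\omega_0,\omega_1\asymp\Theta(s)$, where $\Theta=I$ or $\Theta=s^m$ with any $m\ge1$, then $u_y\asymp\Theta(U-u)$ for $t\le T$.*

**Theorem 3.** *Suppose $p_x(0,x_0)>0$ for some $x_0\in(0,X)$. For any admissible $(u_0,u_1)$, the lifespan for the data $u_0(x,y/L)$, $u_1(t,y/L)$ tends to $0$ as $L\to\infty$. Consequently, when $U=U(x)$, all admissible data give global solutions if and only if $p_x\le0$.*

**What is new.** The data of [JLY, Assumptions 1.2] are admissible and compatible to order $2$. Thus we extend the existence, uniqueness, smoothness and matching-rate conclusions of their Theorem 1.3 to all favorable pressures, all wall velocities and all $m\ge1$. For existence and uniqueness we remove the matching rate and the weighted derivative hypotheses altogether. Smoothness for $t,x>0$ needs neither compatibility nor differentiability of $\omega_i$. Part (b) shows that, for any pressure, no singularity can form while the wall shear stays bounded below.

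We do not prove the weighted derivative bounds at $y=\infty$ that [JLY] obtain for their data. For those data, the two solutions coincide by uniqueness.

**Method.** Even reflection in $z$ turns the wall problem into an interior problem for $\partial_t+|z|\partial_x$. We treat it by the kinetic De Giorgi method of Golse, Imbert, Mouhot and Vasseur [GIMV] (see Zhu [Z] for general transport fields), together with Kruzhkov's logarithmic transform, as used in [XZZ, JLY]. Higher regularity follows by the perturbation and difference-quotient arguments of [CC]. The $L^1$ structure of the equation for $1/\omega$ was exploited in [XZ, XZZ, JLY].

The main new estimate is the lower bound on the wall shear in Lemmas 3.4 and 3.5. No result of [JLY] is used.

## 2. Local regularity

Let $O'\Subset O\subset\mathbb R^3$ be bounded open sets, and let $O^+=O\cap\{z\ge0\}$. We say that $\mathcal Tg=\partial_zH+G$ holds *with zero flux* in $O^+$ if
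$$\int_{O^+}(g\mathcal T\phi-H\phi_z+G\phi)=0\qquad\text{for all }\phi\in C_c^\infty(O).$$
Extend $g,G$ evenly and $H$ oddly in $z$. Testing with $\phi(z)+\phi(-z)$ shows that $(\partial_t+|z|\partial_x)g=\partial_zH+G$ across $z=0$.

We therefore study
$$
\mathcal T_bg:=(\partial_t+b(z)\partial_x)g=\partial_z(ag_z+cg+F)+G,\qquad b=b_\sigma(z)=|z+\sigma|-\sigma,\tag{2.1}
$$
where $\sigma\ge0$ and the coefficients are measurable, with $\lambda\le a\le\lambda^{-1}$ and $|c|\le\lambda^{-1}$. Solutions and subsolutions are distributional, with $g,g_z\in L^2_{\rm loc}$. Constants may depend on $\lambda$, a bound for $O$, and $\operatorname{dist}(O',\partial O)$, but not on $\sigma$.

Let $Q_r=(-r^2,r^2)\times(-r^3,r^3)\times(-r,r)$. The *zoom* at $(t_0,x_0,z_0)$ is the map
$$(t,x,z)\mapsto(t_0+r^2t,\ x_0+r^3x+b(z_0)r^2t,\ z_0\pm rz),$$
where the sign is that of $z_0+\sigma$. It preserves the form of (2.1). It replaces $\sigma$ by $|z_0+\sigma|/r$, multiplies $c,F$ by $\pm r$, and multiplies $G$ by $r^2$. On $Q_1$ we may assume $\sigma\le1$.

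Mollification in $(t,x)$ commutes with $\mathcal T_b$. Hence, if $\mathcal T_bg=\partial_zH+G$ with $H,G\in L^2_{\rm loc}$, and $\Psi\in C^2$ has bounded second derivative, then
$$
\mathcal T_b\Psi(g)=\partial_z(\Psi'(g)H)-\Psi''(g)g_zH+\Psi'(g)G.\tag{2.2}
$$
For subsolutions this holds with $\le$, provided $\Psi'\ge0$ on an interval containing the range of $g$.

**Lemma 2.1.** *Let $g\ge0$ be a subsolution in $Q_1$ with $c=0$. For $\frac12\le r<r'\le1$,*
$$\|g_z\|_{L^2(Q_r)}+\|g\|_{L^{9/4}(Q_r)}\le C(r'-r)^{-2}\|(g,F,G)\|_{L^2(Q_{r'})}.$$

*Proof.* Let $\chi$ be a cutoff between $Q_r$ and $Q_{r'}$. Testing (2.2), for $\Psi(g)=g^2$, with $\chi^2$ gives $\|\chi g_z\|_2\le C(r'-r)^{-1}\|(g,F,G)\|_{L^2(Q_{r'})}$. So $h=\chi^2g$ satisfies
$$\mathcal T_bh-h_{zz}+h\le\partial_zH_1+H_0\quad\text{in }\mathbb R^3,$$
with $\|H_i\|_2$ bounded by the right side of the claim. Modify $b$ outside $[-1,1]$ to be bounded and $1$-Lipschitz.

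We solve the corresponding equality by Fourier transform in $(t,x)$:
$$im\varphi-\varphi''+\varphi=\hat H_1'+\hat H_0,\qquad m(z)=\tau+b(z)\xi .$$
Lax–Milgram gives $\|\varphi\|_{H^1_z}\le CN$, where $N=\|\hat H_0\|_{L^2_z}+\|\hat H_1\|_{L^2_z}$. Let $\bar h$ be the inverse transform of $\varphi$. Mollifying $h-\bar h$ in $(t,x)$ and testing with its positive part gives $0\le h\le\bar h$.

Let $k=|(\tau,\xi)|\ge1$ and $\nu=k^{2/3}$. The function $m/(m^2+\nu^2)$ has $W^{1,\infty}_z$ norm at most $Ck^{-1/3}$. Testing with its product with $\bar\varphi$ gives
$$\int\frac{m^2}{m^2+\nu^2}|\varphi|^2dz\le Ck^{-1/3}N^2 .$$
Also $\int_{-1}^1\nu^2/(m^2+\nu^2)\,dz\le C\nu/k$. Indeed, either $|\xi|\ge k/4$ and $m$ has slope $\pm\xi$ on at most two intervals, or $|m|\ge k/2$ on $[-1,1]$. Since $\|\varphi\|_\infty\le CN$, we obtain $\int_{-1}^1|\varphi|^2dz\le Ck^{-1/3}N^2$. This bounds $\bar h$ in $H^{1/6}(\mathbb R^2\times(-1,1))\subset L^{9/4}$. ∎

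**Lemma 2.2.** *Every subsolution in $O$ satisfies*
$$\sup_{O'}g\le C\big(\|g_+\|_{L^2(O)}+\|F\|_{L^\infty(O)}+\|G\|_{L^\infty(O)}\big).$$
*Only the bounds for $a,c$ on $\{g>0\}$ enter $C$. If $b=|z|$, the lemma also holds with $O,O'$ replaced by their intersections with $S=\{t<T,\ x<X\}$, uniformly in $T,X\in(-\infty,\infty]$.*

*Proof.* Fix $\Psi\in C^2$ with $\Psi=0$ on $(-\infty,0]$, $\Psi'=1$ on $[1,\infty)$ and $0\le\Psi''\le2$. The function $h=\eta\Psi((g-k)/\eta)$ satisfies $(g-k-\eta)_+\le h\le(g-k)_+$. By (2.2) and Young's inequality,
$$
\mathcal T_bh\le\partial_z\big(ah_z+\Psi'\cdot(cg+F)\big)+\Psi'G+\frac{\Psi''}{4\lambda\eta}(cg+F)^2,\tag{2.3}
$$
where $\Psi',\Psi''$ are evaluated at $(g-k)/\eta$.

By zooming and homogeneity, it suffices to show that $g\le1$ on $Q_{1/2}$ when $|F|,|G|\le1$ and $\|g_+\|_{L^2(Q_1)}$ is small. Put
$$k_n=1-2^{-n},\qquad r_n=\tfrac12(1+2^{-n}),\qquad E_n=\int_{Q_{r_n}}(g-k_n)_+^2,$$
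and take $\eta=2^{-n-2}$, $k=k_n+\eta$. The sources in (2.3) are bounded by $C\eta^{-2}(g-k_n)_+$, and $|\{g>k\}\cap Q_{r_n}|\le\eta^{-2}E_n$. Lemma 2.1 and Hölder's inequality give $E_{n+1}\le C^{n+1}E_n^{10/9}$. Hence $E_n\to0$ if $E_0$ is small.

For the remaining statements take $k=0$ and $\eta>\|F\|_\infty+\|G\|_\infty$. Since $|\Psi'g-h|\le\eta$, (2.3) shows that $h\ge0$ is a subsolution of (2.1) with sources bounded by $C\eta$. On $\{g\le0\}$ we have $h=h_z=0$, so $a$ and $c$ may be redefined there. If $b=|z|$, let $\zeta(t,x)\in[0,1]$ be smooth, supported in $S$, and nonincreasing in both variables. Then $\mathcal T_b\zeta\le0$, so $\zeta h$ is a subsolution in all of $O$. Apply the first statement and let $\zeta\uparrow1_S$. ∎

**Lemma 2.3.** *Suppose $\mathcal Tg_n=\partial_zH_n+G_n$ in an open set, with $g_n,\partial_zg_n,H_n,G_n$ bounded in $L^1_{\rm loc}$. Then $(g_n)$ is precompact in $L^1_{\rm loc}$.*

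*Proof.* After a cutoff, $(\mathcal T-\partial_z^2)g_n=\partial_z\tilde H_n+\tilde G_n$, with all three functions bounded in $L^1$ and supported in a fixed compact set. Thus $g_n=\int(\Gamma\tilde G_n-\partial_{z'}\Gamma\,\tilde H_n)$, where, for $\tau=t-t'>0$,
$$\Gamma=\frac{\sqrt3}{2\pi\tau^2}\exp\Big(-\frac{(z-z')^2}{4\tau}-\frac{3(x-x'-\tau(z+z')/2)^2}{\tau^3}\Big)$$
is Kolmogorov's kernel. We have $\iint\Gamma\,dx\,dz=1$ and $\iint|\partial_{z'}\Gamma|\,dx\,dz\le C\tau^{-1/2}$. So the part $\tau\lesssim\varepsilon$ contributes $O(\sqrt\varepsilon)$ in $L^1$. The remaining part has a smooth kernel and is compact. ∎

**Lemma 2.4.** *There is an irrational $\alpha_0=\alpha_0(\lambda)\in(0,1)$ such that bounded solutions with $c=0$ satisfy*
$$\|g\|_{C^{\alpha_0}(O')}\le C\|(g,F,G)\|_{L^\infty(O)}.$$

*Proof.* Let $B^-$ be the disc of radius $1/20$ about $(t,x)=(-\frac12,-\frac14)$, and let $Q^-=B^-\times(-1,1)$.

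*Claim.* There is $\varepsilon>0$ with the following property. If $0\le g\le1$ is a solution in $Q_1$, $|F|,|G|\le\varepsilon$, and $g\ge\frac12$ on at least half of $Q^-$, then $g\ge\varepsilon$ on $Q_{1/10}$.

Suppose this fails along a sequence $\varepsilon\to0$. Put $L=\log(1/\varepsilon)$ and
$$V_\varepsilon=L^{-1}\log\frac2{g+\varepsilon}\in[0,2].$$
By (2.2), with some $|\tilde F|,|\tilde G|\le1/L$,
$$
\mathcal T_bV_\varepsilon=\partial_z(a\partial_zV_\varepsilon+\tilde F)-L\,\partial_zV_\varepsilon\,(a\partial_zV_\varepsilon+\tilde F)+\tilde G .
$$
The last two terms together are at most $-\frac12\lambda L|\partial_zV_\varepsilon|^2+C/L$. So $V_\varepsilon$ is a subsolution with sources $O(1/L)$, and testing with $\chi^2$ shows that $L|\partial_zV_\varepsilon|^2$ is bounded in $L^1_{\rm loc}$.

On $\{z>0\}$ we have $b=z$, so Lemma 2.3 applies there. Since $\partial_zV_\varepsilon\to0$ in $L^2_{\rm loc}$, a subsequence converges in $L^2_{\rm loc}(Q_1)$ to a function $V(t,x)\ge0$. It satisfies $V_t+zV_x\le0$ for every $z\in[0,1]$. Hence, at Lebesgue points, $V(t,x)\le V(t',x')$ whenever $0<x-x'<t-t'$.

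Now $V_\varepsilon\le L^{-1}\log4$ on half of $Q^-$, so $V$ vanishes on a subset of $B^-$ of positive measure. Therefore $V=0$ on $Q_{1/5}$, and Lemma 2.2 gives $\sup_{Q_{1/10}}V_\varepsilon\to0$. But $g<\varepsilon$ implies $V_\varepsilon>1$. This proves the claim.

Normalize $g$ to take values in $[0,1]$ and apply the claim to $g$ or $1-g$. We get
$$\operatorname{osc}_{Q_{1/10}}g\le(1-\varepsilon)\max\{\operatorname{osc}_{Q_1}g,\ (\|F\|_\infty+\|G\|_\infty)/\varepsilon\}.$$
Iterate this at each point. A zoomed cylinder of size $r$ contains a Euclidean ball of radius comparable to $r^3$, so the lemma follows. ∎

Write $\delta_h$ for a difference of step $h$ in $t$ or in $x$.

**Lemma 2.5** (cf. [CC, Lemma 5.6]). *Let $g$ be bounded. Suppose that for all $O'\Subset O''\Subset O$ and small $h$,*
$$\|\delta_hg\|_{C^{\alpha_0}(O')}\le C(\|\delta_hg\|_{L^\infty(O'')}+|h|).$$
*Then $\|\delta_hg\|_{C^{\alpha_0}(O')}\le C|h|$.*

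*Proof.* If $\delta_hg=O(|h|^\gamma)$ with $0\le\gamma<1$, the hypothesis gives $\delta_h^2g=O(|h|^{\gamma+\alpha_0})$. Summing $\delta_{2h}g=2\delta_hg+\delta_h^2g$ dyadically gives $\delta_hg=O(|h|^{\min(\gamma+\alpha_0,1)})$ on a smaller set, provided $\gamma+\alpha_0\ne1$. Starting from $\gamma=0$, we reach exponent $1$ in finitely many steps. Then apply the hypothesis once more. ∎

**Lemma 2.6.** *Let $g$ be a bounded solution of $\mathcal Tg=\partial_z(ag_z+F)$ with zero flux in $O^+$, where $a,F\in C^\alpha(O^+)$ and $0<\alpha<1$. Then, for some $\alpha'>0$,*
$$\|g_z\|_{C^{\alpha'}(O'^+)}\le C(\|g\|_\infty+\|F\|_{C^\alpha}),$$
*where $C$ also depends on $\alpha$ and $\|a\|_{C^\alpha}$.*

*Proof. Step 1.* Let $|h|\le1$ solve $\mathcal T_bh=a_0h_{zz}$ in $Q_1$, with $a_0\in[\lambda,\lambda^{-1}]$ constant. Its differences in $t$ and $x$ solve the same equation. So Lemmas 2.4 and 2.5 bound $h_t$ and $h_x$ on $Q_{1/2}$. The equation then bounds $h_{zz}$, and hence $h_z$. Let $C_0$ be a common bound, and fix $\theta\le\frac12$ with $3C_0\theta^2<\theta^{1+\alpha}$.

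There is $\varepsilon>0$ with the following property. If $|g|\le1$ solves $\mathcal T_bg=\partial_z(ag_z+F)$ in $Q_1$ with $|a-a_0|,|F|\le\varepsilon$, then
$$|g-\ell|\le\theta^{1+\alpha}\ \text{ on }Q_\theta$$
for some affine $\ell(z)$ with $|\ell'|\le C_0$. Otherwise, by Lemmas 2.1 and 2.4, a sequence of counterexamples would converge locally uniformly to an $h$ as above. The choice $\ell=h(0)+h_z(0)z$ would give a contradiction.

*Step 2.* Fix $\xi_0\in O'^+$, and put $a_0=a(\xi_0)$ and $\gamma=F(\xi_0)/a_0$. The function $g+\gamma z$ solves the zero-flux problem with source $F-\gamma a$, which vanishes at $\xi_0$. Reflect it, zoom at $\xi_0$ with a small fixed radius, and divide by a constant. We may then assume that $|g|\le1$ on $Q_1$ and
$$|a-a_0|,\ |F|\le\varepsilon'r^\alpha\ \text{ on }Q_r\quad(r\le1),\qquad \varepsilon'=\varepsilon\big/\big(1+\tfrac{C_0}{1-\theta^\alpha}\big).$$
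Starting from $\ell_0=0$, we construct affine functions $\ell_n(z)$ with
$$|g-\ell_n|\le\theta^{n(1+\alpha)}\text{ on }Q_{\theta^n},\qquad|\ell_{n+1}'-\ell_n'|\le C_0\theta^{n\alpha}.$$
Indeed, $\theta^{-n(1+\alpha)}(g-\ell_n)$, rescaled to $Q_1$, has source $\theta^{-n\alpha}(F+(a-a_0)\ell_n')$. This is at most $\varepsilon$ in size, so Step 1 applies.

Thus $g(t,x,\cdot)$ has a uniform $C^{1,\alpha}$ expansion at every point with $z\ge0$, and is locally bounded in $C^{1,\alpha}_z$. Interpolating with Lemma 2.4 gives Hölder continuity of $g_z$ in all variables. ∎

**Proposition 2.7.** *Let $A$ be smooth and positive near a compact interval containing the range of $f$. Suppose that $f_z\in L^2_{\rm loc}(O^+)$ and that*
$$\mathcal Tf=\partial_z(A(f)f_z-Pf+v_w)$$
*with zero flux in $O^+$. Then $f\in C^\infty(O^+)$. Its $C^k(O'^+)$ norms are bounded in terms of $k$, $A$, the interval, the sets, and bounds for $P,v_w$ and their derivatives.*

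*Proof.* We show by induction on $k$ that all $(t,x)$-derivatives of $f$ and $f_z$ of order at most $k$ are locally Hölder continuous on $O^+$. For $k=0$, apply Lemma 2.4 and then Lemma 2.6.

Assume the statement for $k$, and let $g$ be a $(t,x)$-derivative of $f$ of order $k$. Then $\mathcal Tg=\partial_z(A(f)g_z+\mathcal F)$ with zero flux. Here $\mathcal F$ is a smooth function of $t,x,g$ and of the $(t,x)$-derivatives of $f,f_z$ of order less than $k$. So $\delta_hg$ solves a zero-flux equation whose coefficient is a translate of $A(f)$ and whose source is
$$F_h=g_z\,\delta_hA(f)+\delta_h\mathcal F .$$
By the induction hypothesis, $|F_h|\le C(|\delta_hg|+|h|)$. Lemmas 2.4 and 2.5 then bound $\delta_hg/h$ in $C^{\alpha_0}_{\rm loc}$. Consequently $F_h/h$ is locally bounded in a Hölder space. By Lemma 2.6, so is $\delta_hg_z/h$. This completes the induction.

The remaining derivatives are obtained by differentiating $A(f)f_{zz}=\mathcal Tf+Pf_z-A'(f)f_z^2$. ∎

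Taking $A(f)=f^{-2}$, we see that every solution is smooth in $\Omega$ and satisfies (1.3) pointwise.

## 3. A priori estimates

Fix $K\ge\sup|U_x|$ and $\bar U\ge\sup U$ on $[0,T]\times[0,X]$. Constants may now depend on $U,v_w,X$ and an upper bound for $T$. For small $\delta>0$ put
$$\psi=\psi_\delta=(e^{-Kt}s-\delta)_+ .$$
Since $\mathcal Ds=-sU_x$, we have $\mathcal D\psi\le0$.

We say that $f$ has *strong traces* $f_0,f_1$ if, for each $\chi\in C_c^\infty(\Omega^*)$, as $h\downarrow0$,
$$(\chi f)(h,x+h,z)\to\chi f_0\ \text{ in }L^2(dx\,dz),\qquad(\chi f)(t+h,h,z)\to\chi f_1\ \text{ in }L^2(z\,dt\,dz).$$

**Lemma 3.1.** *Let $f\in C^\infty(\Omega)$ satisfy (1.4), with $f,f_z,J\in L^2_{\rm loc}(\Omega^*)$. Then $f$ has strong traces $f_0,f_1$.*

*Proof.* Let $\mathcal H=L^2(\mathbb R_+^2;H^1(\mathbb R_+))$. Let $W$ be the space of $g\in\mathcal H$ with $\mathcal Tg\in\mathcal H^*$ and support in a fixed cube $[0,r]^3$. Then $\chi f\in W$ for large $r$. Elements smooth in $(t,x)$ are dense in $W$, by one-sided mollification. For such elements,
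$$\int_{t=0}g^2+\int_{x=0}zg^2=-2\langle\mathcal Tg,g\rangle\le C\|g\|_W^2 .$$
So both traces extend continuously to $W$, and Green's formula holds. Comparison with (1.4) identifies the traces of $\chi f$ as $\chi f_0$ and $\chi f_1$. Finally, $g(\cdot+h,\cdot+h,\cdot)\to g$ in $W$. ∎

We need a comparison principle for a slightly more general equation. Let $\beta$ be smooth with $\beta'<0$, and put $\kappa=-1/\beta'$ and $J[\omega]=P\beta(\omega)+\omega_z$. Equation (1.3) corresponds to $\beta(\omega)=1/\omega$.

**Lemma 3.2.** *Let $\omega,\tilde\omega\in C^2(\Omega)$, and let $\beta(\omega),\beta(\tilde\omega)$ have strong traces. Assume that:*

1. *on the set $\{\omega>\tilde\omega\}$, $\ \mathcal D\omega\le\kappa(\omega)\omega_{zz}$ and $\mathcal D\tilde\omega\ge\kappa(\tilde\omega)\tilde\omega_{zz}$;*
2. *$J[\omega]\ge J[\tilde\omega]$ at the wall points of this set;*
3. *$(\omega-\tilde\omega)_+|_{s=\delta e^{Kt}}\to0$ in $L^1(dt\,dx)$ as $\delta\to0$.*

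*Then $\rho=\beta(\tilde\omega)-\beta(\omega)$ satisfies, for $0<\tau<T$,*
$$e^{-K\tau}\int_{t=\tau}s\rho_+\le\int_{t=0}s\rho_++\int_{x=0,\,t<\tau}zs\rho_+ .$$
*In particular, if $\omega\le\tilde\omega$ at $t=0$ and at $x=0$, then $\omega\le\tilde\omega$.*

*Proof.* The function $q=\omega-\tilde\omega$ has the sign of $\rho$. Where $q>0$, we have $\mathcal D\rho\le q_{zz}$, and $q_z\ge P\rho$ at the wall.

Let $\theta$ be a smooth nondecreasing approximation of $1_{(0,\infty)}$ that vanishes on $(-\infty,0]$. Multiply by $\theta(q)\psi$, integrate by parts in $z$, discard the term $-\int\theta'\psi q_z^2$, and pass to the limit. This gives
$$\int\psi\,\mathcal D\rho_+\,dz\le-P\psi\rho_+|_{z=0}-\int\psi_z\,\partial_zq_+\,dz .$$
The left side equals
$$\partial_t\!\int\psi\rho_+\,dz+\partial_x\!\int z\psi\rho_+\,dz-P\psi\rho_+|_{z=0}-\int\rho_+\mathcal D\psi\,dz .$$
The pressure terms cancel. Since $\mathcal D\psi\le0$, and $\psi_z=-e^{-Kt}$ where $\psi>0$,
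$$\partial_t\!\int\psi\rho_+\,dz+\partial_x\!\int z\psi\rho_+\,dz\le q_+|_{s=\delta e^{Kt}} .$$
Integrate over $(h,\tau)\times(h,X')$ with $X'<X$, and drop the nonnegative outflow. Then let $h\to0$, $\delta\to0$ and $X'\to X$, in this order. ∎

In Lemmas 3.3 and 3.4 we allow the limit in item 2 of the definition of solution to be a constant $\varepsilon\in[0,1]$, called the *top value*. Let $m_\delta>0$ be a lower bound for the data on $\{s\ge\delta\}$, and put
$$M=\sup_{\Omega\cap\{z=0\}}f .$$

**Lemma 3.3.** *A solution with top value $\varepsilon$ satisfies*
$$\omega\le Ne^{Kt}(1+s),\tag{3.1}$$
$$\omega\le\varepsilon+C_1(t^{-1/2}+x^{-1/2})I(s),\tag{3.2}$$
$$\omega\ge\bar U^{-1}\min(m_\delta,1/M)\,\psi_\delta .\tag{3.3}$$
*Here $N$ depends on the data only through their supremum, and $C_1$ does not depend on them.*

*Proof.* In each case we apply Lemma 3.2.

The function $w=Ne^{Kt}(1+s)$ has $\mathcal Dw\ge0=w_{zz}$. For large $N\ge1$ it dominates the data and the top value, and $J[w]\le|P|/N-N\le v_w$. This gives (3.1).

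Next, $I'\ge\frac12$, $sI'\le I$ and $-\frac34\le II''\le-\frac12$. Let $\mu=C_1(t^{-1/2}+x^{-1/2})$ and $w=\varepsilon+\mu I(s)$. Then
$$\mathcal Dw-w^2w_{zz}\ge I(s)\Big(\frac{\mu^3}2-\frac{1+\bar U}{2C_1^2}\mu^3-K\mu\Big),\qquad J[w]\big|_{z=0}\le\frac{|P|}{\mu I(U)}-\frac\mu2 .$$
For large $C_1$, the first expression is nonnegative and the second is at most $v_w$. The traces of $1/w$ are zero. This gives (3.2).

Finally, let $w=\bar U^{-1}\min(m_\delta,1/M)(e^{-Kt}s-\delta)$. It has $\mathcal Dw\le0=w_{zz}$, and it lies below $\omega$ at $t=0$, at $x=0$ and at the wall. To stay within the domain of $\beta$, apply Lemma 3.2 to $w-\eta$ and $\omega$ as follows. On $\{s\geq\delta\}$, which contains the set $\{w>\omega\}$, the solution is bounded below by some $c_0>0$. Replace $\beta$ by a smooth decreasing bi-Lipschitz function on $\mathbb R$ that equals $1/\omega$ from $\min(c_0,m_\delta)$ up to an upper bound for $w$, $\omega$ and the data. The hypotheses on $\{w>\omega\}$ are unchanged, and strong traces are preserved. So $w-\eta\le\omega$ for every $\eta\ge0$, which gives (3.3). ∎

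The next two lemmas bound $M$. Recall that $\Lambda(t)=\sup_x(-Pf)_+|_{z=0}$.

**Lemma 3.4.** *A solution with top value $\varepsilon$ satisfies*
$$\sup_{t<T}\iint(f\psi)^{16}dx\,dz+\int_\Omega(f\psi)^{16}\omega_z^2\le C\big(m_\delta,\|\Lambda\|_{L^2(0,T)}\big).$$

*Proof.* Put $n=16$, $Z=f\psi$, $E=\int Z^ndz$ and $D=\int Z^n\omega_z^2\,dz$. From $\mathcal Df=-\omega_{zz}$ and $\mathcal D\psi\le0$ we get $\mathcal DZ^n\le-n\psi Z^{n-1}\omega_{zz}$. Also
$$\partial_z(\psi Z^{n-1})=n\psi_zZ^{n-1}-(n-1)Z^n\omega_z .\tag{3.4}$$
Integrate in $z$, using $\omega_z=v_w-Pf$ at the wall:
$$
\partial_tE+\partial_x\!\int zZ^ndz+n(n-1)D\le\big(nv_w-(n-1)Pf\big)\psi Z^{n-1}\Big|_{z=0}+n^2\!\int Z^{n-1}|\omega_z|\,dz .
$$
The factor in parentheses is at most $C(1+\Lambda)$. Integrating (3.4) gives
$$\psi Z^{n-1}|_{z=0}\le C(1+E)+C\sqrt{DE}.$$
The last integral is at most $C\sqrt{D(1+E)}$. By Young's inequality,
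$$\partial_tE+\partial_x\!\int zZ^ndz+D\le C(1+\Lambda^2)(1+E).$$
Integrate in $(t,x)$. The initial and inflow terms converge to those of the data, by Lemma 3.1 and the boundedness of $Z$. Gronwall's lemma completes the proof. ∎

**Lemma 3.5.** *Let $\delta=\frac14e^{-KT_1}\inf U$, where $T_1\ge T$. Every solution satisfies $M\le C(\delta,m_\delta,\|\Lambda\|_{L^2(0,T)})$.*

*Proof.* Let $z_1=\frac12\inf U$, so that $\psi\ge\delta$ for $z\le z_1$. We may assume $M\ge\max(1,2/m_\delta)$ and $M^{-3}<z_1$. By (3.3) and Lemma 3.4,
$$f\le CM\ \text{ for }z\le z_1,\qquad|\{f>M/2,\ z\le z_1\}|\le CM^{-16}.\tag{3.5}$$

Let $g=f/M-\frac12$ for $t,x>0$. Extend it by zero to $t<0$ or $x<0$, and evenly in $z$. The data satisfy $f_i\le M/2$ for $z\le z_1$. Hence (1.4) gives
$$(\partial_t+|z|\partial_x)g\le\partial_z(f^{-2}g_z+F)\quad\text{in }\{t<T,\ x<X,\ |z|<z_1\}.$$
Here $F=\operatorname{sgn}(z)(v_w-Pf)/M$ for $t,x>0$, and $F=0$ otherwise. By (3.5), $|F|\le C$.

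Fix a wall point $(t_0,x_0,0)\in\Omega$, and rescale by
$$(t,x,z)=(t_0+M^{-4}t',\ x_0+M^{-7}x',\ M^{-3}z').$$
The transport operator keeps its form. The source becomes $F/M$. The diffusion coefficient becomes $M^2f^{-2}$, which lies in $[C^{-2},4]$ on $\{g>0\}$. The Jacobian is $M^{-14}$, so by (3.5) the rescaled $g_+$ has $L^2$ norm at most $C/M$ on the part of $Q_1$ where $t<T$, $x<X$.

Lemma 2.2 gives $g(t_0,x_0,0)\le C/M$. Taking the supremum over wall points yields $\frac12\le C/M$. ∎

## 4. Existence, uniqueness and continuation

### 4.1. Uniqueness and Theorem 2(a)

By Proposition 2.7 and Lemma 3.1, Lemma 3.2 applies to any two solutions. Its third hypothesis holds by dominated convergence. This proves (1.5) and uniqueness.

By (3.2), $\int_0^Uf\,dz=\infty$ for $t,x>0$. So $y=\int_0^uf\,dz$ defines a smooth $u$ for all $y\ge0$, with $u\to U$ as $y\to\infty$. By (1.2), it solves (1.1). By Lemma 3.1 and the local boundedness of $f$, the primitives $\int_0^zf$ attain their data in $L^1_{\rm loc}$. Hence so do their monotone inverses $u$.

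### 4.2. Local existence

Fix $K,\bar U,N$ for the time interval $[0,1]$, and put $N_1=Ne^K(1+\bar U)$. Let $T\le1$ and let $\varepsilon>0$ be small.

Choose a smooth nondecreasing $\kappa$ on $\mathbb R$, bounded above and below by positive constants, with $\kappa(\omega)=\omega^2$ on $[\varepsilon,N_1]$. Define $\beta$ by $\beta'=-1/\kappa$ and $\beta(\varepsilon)=1/\varepsilon$, and put $A=\kappa\circ\beta^{-1}$.

**Step 1: a truncated problem.** We solve (1.4) with $J=Pf-A(f)f_z$, with data $f_i^\varepsilon=1/\max(\omega_i,\varepsilon)$, and with $f=1/\varepsilon$ at $z=U$. Write $f=g+1/\varepsilon$ and $g_i=f_i^\varepsilon-1/\varepsilon$, with $g$ in
$$\mathcal H_0=\{g:\ g,g_z\in L^2(\Omega),\ g|_{z=U}=0\}.$$
For measurable $h$, freeze $a=A(h+1/\varepsilon)$. With test functions $e^{-\gamma t}\phi$, the linear problem reads $\mathcal E(g,\phi)=\mathcal L(\phi)$ for all $\phi\in C_c^\infty(\Omega^*)$, where
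$$\mathcal E(g,\phi)=\int_\Omega e^{-\gamma t}\big(\gamma g\phi-g\mathcal T\phi+(ag_z-Pg)\phi_z\big),$$
$$\mathcal L(\phi)=\int_\Omega e^{-\gamma t}(P/\varepsilon-v_w)\phi_z+\int_{t=0}g_0\phi+\int_{x=0}e^{-\gamma t}zg_1\phi .$$
Put $\|\phi\|_*^2=\|\phi\|_{\mathcal H_0}^2+\int_{t=0}\phi^2+\int_{x=0}z\phi^2$. For large $\gamma$ we have, uniformly in $h$,
$$\mathcal E(\phi,\phi)\ge c\|\phi\|_*^2,\qquad|\mathcal L(\phi)|\le C\|\phi\|_* .$$
Each $\mathcal E(\cdot,\phi)$ is continuous on $\mathcal H_0$. These are the hypotheses of Lions' form of the Lax–Milgram theorem [L, Ch. III, Thm. 1.1]. It gives a solution with $\|g\|_{\mathcal H_0}\le C_2$, uniformly in $h$. Any such solution satisfies $\mathcal Tg=\partial_zH$ with $\|H\|_2\le C_3$.

Let $\mathcal K$ be the set of all $g\in\mathcal H_0$ with these two bounds. It is convex, and it is compact in $L^1(\Omega)$ by Lemma 2.3. Assign to $h\in\mathcal K$ the nonempty convex set of solutions in $\mathcal K$. This map has closed graph: along a convergent sequence, $a$ converges strongly in $L^2$ and $g_z$ converges weakly.

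A closed-graph map from a compact convex subset of a Banach space into its nonempty convex subsets has a fixed point [BK]. This solves the truncated problem.

By Lemma 2.2, applied to the reflections of $\pm f$, the solution is locally bounded in $\Omega$. By Proposition 2.7 it is smooth there, and by Lemma 3.1 it has strong traces. The function $\omega^\varepsilon=\beta^{-1}(f)$ satisfies
$$\mathcal D\omega^\varepsilon=\kappa(\omega^\varepsilon)\omega^\varepsilon_{zz},\qquad J[\omega^\varepsilon]|_{z=0}=v_w .$$
Since $g\in\mathcal H_0$, it tends to $\varepsilon$ at the top in $L^2(dt\,dx)$.

**Step 2: removing the truncation.** The barrier in (3.1) takes values in $[\varepsilon,N_1]$. So Lemma 3.2 gives $\omega^\varepsilon\le N_1$.

Let $z_1=\frac12\inf U$, and let $m\in(0,1]$ bound the data from below for $z\le z_1$. Choose $\zeta\in C_c^\infty([0,z_1))$ with
$$0\le\zeta\le m,\qquad\zeta(0)=m/2,\qquad\zeta'(0)=\sup|v_w|+4\sup|P|/m .$$
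Put $N_2=\sup(|P||\zeta'|+|\zeta''|)$ and $w=\zeta(z)-N_2t$. Take $T=\min(1,m/(4N_2))$ and $\varepsilon\le m/4$.

Since $\kappa(w)\le\kappa(1)=1$, we have $\mathcal Dw\le\kappa(w)w_{zz}$. At the wall, $w\in[m/4,m/2]$ and $J[w]\ge v_w$. Hence $\omega^\varepsilon\ge w$, and so $\omega^\varepsilon\ge m/4\ge\varepsilon$ at the wall. Comparison with the constant $\varepsilon$ now gives $\omega^\varepsilon\ge\varepsilon$.

Thus $\omega^\varepsilon$ solves the untruncated problem with top value $\varepsilon$ and with $M\le4/m$. The time $T$ does not depend on $\varepsilon$.

**Step 3: the limit.** Lemmas 3.3 and 3.4 and Proposition 2.7 apply uniformly in $\varepsilon$. Along a subsequence, $\omega^\varepsilon\to\omega$ in $C^\infty_{\rm loc}(\Omega)$, and $\omega_z^\varepsilon\rightharpoonup\omega_z$ in $L^2_{\rm loc}(\Omega^*)$. The bounds (3.1)–(3.3) and the identity (1.4) pass to the limit. By (3.2), $\omega\to0$ as $z\to U$. So $\omega$ is a solution.

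### 4.3. Proof of Theorem 2(b)

Local existence and uniqueness define the maximal solution. Suppose that $T^*<\infty$ and $\Lambda\in L^2(0,T^*)$.

Lemma 3.5, with $T_1=T^*$, bounds $M$ uniformly for $T<T^*$. By Lemmas 3.3 and 3.4, $\omega$ is bounded up to time $T^*$. On each set $\{s\ge\delta\}$ it is also bounded below, with $\omega_z\in L^2$.

Along some sequence $t_n\uparrow T^*$, the functions $f(t_n)$ converge locally weak-$*$ to a limit $f^*$. The function $1/f^*$ is an admissible initial datum at time $T^*$. For test functions that need not vanish at $T^*$, the left side of (1.4), taken over $t<T^*$, equals $\int_{t=T^*}f^*\phi$.

By §4.2 there is a solution starting from $f^*$ at time $T^*$. Adding the two weak formulations extends $\omega$ beyond $T^*$. This contradicts maximality. ∎

## 5. Regularity up to $t=0$ and $x=0$

We prove Theorem 2(c). Let the data be compatible to order $k\ge2$, and put $d=\min(t,x)$. We work near a point of $\Omega^*\cap\{d=0\}$.

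**Step 1: $f-f^\circ=O(d^k)$.** Extend $\rho=f-f^\circ$, $R$ and $B$ by zero to $\{d<0\}$. The weak formulations for $f$ and $f^\circ$ have the same data terms. So across $\{d=0\}$ we have, with zero flux,
$$\mathcal T\rho=\partial_z(f^{-2}\rho_z+c\rho-B)-R,\qquad c=-P-f^\circ_z\frac{f+f^\circ}{(ff^\circ)^2}.$$
Reflect in $z$, and take small neighborhoods $O_0\Supset O_1\Supset\dots\Supset O_{2k}$ of the point. For $0<\eta<1$, let $e_j=\sup_{O_j\cap\{t<\eta\}}|\rho|$.

In $O_0\cap\{t<\eta\}$, the function $\rho$ vanishes outside a set of measure $C\eta$, and $|R|+|B|\le C\eta^k$. Lemma 2.2, applied to $\pm\rho$ with $S=\{t<\eta\}$, gives
$$e_{j+1}\le C\eta^{1/2}e_j+C\eta^k .$$
Hence $e_{2k}\le C\eta^k$. The same argument applies with $S=\{x<\eta\}$. This proves Step 1.

**Step 2: derivatives.** Let $\xi_0=(t_0,x_0,z_0)\in\Omega$ be near the chosen point. Put $r=c_0\sqrt{d(\xi_0)}$, with $c_0$ small and fixed, and $z_*=(z_0-r)_+$. Consider the map
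$$(t,x,z)\mapsto(t_0+r^2t,\ x_0+r^3x+z_*r^2t,\ z_*+rz).$$
It preserves (1.3), with $P,v_w$ multiplied by $r$.

Let $O$ be the ball of radius $\frac12$ about the preimage $(0,0,\min(z_0/r,1))$ of $\xi_0$. The image of $O^+$ lies where $d\asymp r^2$, and $O$ meets $\{z=0\}$ only if $z_*=0$. Proposition 2.7 therefore bounds all derivatives of the rescaled $f$ on a smaller concentric ball intersected with $\{z\ge0\}$, uniformly in $\xi_0$.

Let $\Pi$ be the Taylor polynomial of $f^\circ$ at $\xi_0$ of degree $2k-1$. By Step 1, the rescaled $f-\Pi$ is $O(r^{2k})$. It is also bounded in every $C^n$. By interpolation, it is $O(r^{2k-1/2})$ in every fixed $C^n$. Scaling back gives
$$|\partial_t^i\partial_x^j\partial_z^l(f-f^\circ)(\xi_0)|\le Cr^{2k-1/2-3i-3j-l}\le Cr^{1/2}\qquad(3i+3j+l\le2k-1).$$
So these derivatives of $f$ extend continuously to $\Omega^*$. For $k=2$ we obtain $f\in C^1(\Omega^*)$. If $k$ is arbitrary, we obtain $f\in C^\infty(\Omega^*)$.

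Since $u_0,u_1<U$, we have $\int_0^Uf\,dz=\infty$ also on $\{d=0\}$. The inverse function theorem, applied to $y=\int_0^uf\,dz$, transfers this regularity to $u$ and to $u_y=\omega(t,x,u)$. ∎

**Proof of Theorem 1.** If $p_x\le0$, then $\Lambda\equiv0$. So $T^*=\infty$ for every $X$, by Theorem 2(b). By uniqueness, the solutions for different $X$ agree. Parts (a) and (c) of Theorem 2 give the regularity. ∎

## 6. Decay rates and breakdown

**Proof of Theorem 2(d).** The first bound is (3.2).

For the second, note that $0\le s\Theta'\le C\Theta$ and $\Theta\Theta''\ge-1$. Also, $\omega$ is bounded above and below at the wall. Thus, for small $c$ and large $\gamma$, the function $ce^{-\gamma t}\Theta(s)$ is a subsolution that lies below $\omega$ at $t=0$, at $x=0$ and at the wall. Lemma 3.2 gives the lower bound.

For the upper bound let $w=Ce^{\gamma t}\Theta(s)$, with $C$ large. If $\Theta=I$ or $\Theta=s$, then $w_{zz}\le0\le\mathcal Dw$ for large $\gamma$, and so $\omega\le w$.

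If $\Theta=s^m$ with $m>1$, the case $\Theta=s$ already gives $\omega\le C's$. On the set $\{\omega>w\}$ we then have
$$ww_{zz}=m(m-1)w^2/s^2\le m^2C'^2 .$$
So $w$ is a supersolution on that set if $\gamma\ge mK+m^2C'^2$, and Lemma 3.2 applies. ∎

**Proof of Theorem 3.** Near $(0,x_0)$ we have $P\le-p_0<0$. Fix a small $t_1>0$. Take a nonzero smooth $\phi_0(x,z)\ge0$ with compact support in $\{|x-x_0|<t_1,\ 0<z<p_0t_1/2\}$.

Let $\phi$ solve $\mathcal D\phi=0$ with $\phi|_{t=0}=\phi_0$. It is constant along the curves $\dot x=z$, $\dot z=P$. For small $t_1$, the curves issuing from $\operatorname{supp}\phi_0$ stay near $(x_0,0)$ until time $t_1$, and they lie in $\{z<0\}$ for $t_1/2\le t\le t_1$. So $\phi$ is a test function in (1.4) with $T=t_1$.

The stretched data have initial value $Lf_0$. Suppose their lifespan exceeds $t_1$. Then (1.4) and an integration by parts give
$$L\int f_0\phi_0=-\int_\Omega(\omega_z-v_w)\phi_z=\int_\Omega\omega\,\phi_{zz}+\int_{z=0}(\omega\phi_z-v_w\phi).$$
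By (3.2), the right side is bounded independently of the data. This is impossible for large $L$. Since $t_1$ was arbitrarily small, the lifespan tends to zero.

If $U=U(x)$, then $p_x$ does not depend on $t$. The last assertion therefore follows from this and Theorem 1. ∎
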